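\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{vojta}{Vojta's inequality}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\covol}{covol}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
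\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\house}[1]{\lVert #1\rVert}
\renewcommand{\epsilon}{\varepsilon}

\title[Number fields of given discriminant]{Number fields of given discriminant\\ and the conjectures of Linnik, Duke, and Malle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the number of number fields of a fixed degree $n$ in terms of the discriminant. Using the recently proved uniform Bombieri--Lang theorem, we show that $O(|D|^{1/2-1/n+\epsilon})$ fields have discriminant $D$, that $O(X^{1+\epsilon})$ have absolute discriminant at most $X$, and that $O(X^{1/2+\epsilon})$ of the latter have square discriminant. The last two exponents are those conjectured by Linnik and Malle. We then show that Vojta's inequality for rational points over $\QQ$, a proof of which was announced in December 2026, lowers the first bound to $O(|D|^\epsilon)$. This is the discriminant multiplicity conjecture. It carries with it the $\ell$-torsion conjecture for class groups and the upper bound in the weak Malle conjecture for every group.
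\end{abstract}

\maketitle

\section{Introduction}

For an integer $n\geq 2$, let $M_n(D)$ be the number of isomorphism classes of number fields of degree $n$ and discriminant $D$, and put $N_n(X)=\sum_{|D|\leq X}M_n(D)$. These numbers are finite by Hermite's theorem. A conjecture usually attributed to Linnik says that $N_n(X)$ grows linearly. This is known for $n\leq 5$, by the work of Davenport--Heilbronn (1971) \cite{DH} and Bhargava (2005, 2010) \cite{B4,B5}. For general $n$, Schmidt (1995) \cite{Schmidt} proved $N_n(X)\ll X^{(n+2)/4}$. The exponent was lowered for large $n$ by Ellenberg--Venkatesh (2006) \cite{EV06}, by Couveignes (2020) \cite{Couveignes}, and by Lemke Oliver--Thorne (2022) \cite{LOT}, who reached $O(\log^2 n)$.

For a single discriminant, the expected bound is
\begin{equation}\label{eq:DMC}
 M_n(D)\ll |D|^{\epsilon}.
\end{equation}
This was proposed by Duke \cite{Duke} and by Ellenberg--Venkatesh \cite{EV05}, and it is called the \emph{discriminant multiplicity conjecture} in \cite{PTW}. It has been open for every $n\geq3$. For $n=3$, Ellenberg--Venkatesh \cite{EV07} obtained the exponent $1/3+\epsilon$, which Chan--Koymans \cite{CK} improved to about $0.32$. For $S_4$-quartic fields, Kl\"uners \cite{Kluners} obtained $1/2+\epsilon$. For large $n$ we know of no estimate in the literature beyond $M_n(D)\leq N_n(|D|)$.

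In this paper, we bring two statements of Diophantine geometry to bear on these problems. The first is the uniform Bombieri--Lang theorem of Alp\"oge et al.\ \cite{Alpoge}, whose proof has been formalized in Lean. We quote it as Theorem \ref{thm:BL}, in the form given by Ben-Porath \cite{BP}. Write $N_n^{\square}(X)$ for the number of fields counted by $N_n(X)$ whose discriminant is a square.

\begin{theorem}\label{thm:main}
For all $n\geq2$ and $\epsilon>0$,
\begin{align}
 M_n(D)&\ll |D|^{\frac12-\frac1n+\epsilon},\label{eq:given}\\
 N_n(X)&\ll X^{1+\epsilon},\label{eq:all}\\
 N_n^{\square}(X)&\ll X^{\frac12+\epsilon}.\label{eq:square}
\end{align}
\end{theorem}

\begin{rem}
We write $A\ll B$ or $A=O(B)$ if $|A|$ is at most a constant times $B$, and $A\asymp B$ if $A\ll B\ll A$. The constants in our theorems depend on $n$ and $\epsilon$, and on $k$ or $\ell$ where these occur. We do not claim that they are effective.
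\end{rem}

Theorem \ref{thm:main} compares with earlier work as follows:
\begin{itemize}
\item The bound \eqref{eq:all} attains Linnik's exponent in every degree. Earlier exponents all tended to infinity with $n$.
\item The bound \eqref{eq:square} attains the exponent predicted by Malle \cite{Malle} for $A_n$-fields, for every $n\geq3$.
\item If $D$ is a fundamental discriminant, then $\#\Cl(\QQ(\sqrt D))[3]=2M_3(D)+1$ by a theorem of Hasse. So \eqref{eq:given} bounds the $3$-torsion in quadratic class groups by $|D|^{1/6+\epsilon}$.
\end{itemize}

The second statement is Vojta's inequality for rational points over $\QQ$, recalled in Section \ref{sec:Vojta}. Alp\"oge announced a proof of Vojta's conjecture on 7 December 2026 (see the account in \cite{Announcement}). As we have not seen that proof, we keep the inequality as an explicit hypothesis wherever it is used. Theorem \ref{thm:main} does not depend on it.

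\begin{theorem}\label{thm:DMC}
Assume Vojta's inequality. Then $M_n(D)\ll|D|^\epsilon$ for all $n\geq2$ and $\epsilon>0$.
\end{theorem}

For $g\in S_n$, the \emph{index} of $g$ is $n$ minus the number of its cycles. For a nontrivial subgroup $G\subseteq S_n$, let $a(G)$ be the least index of a nonidentity element. By standard reductions (compare \cite{EV05,PTW}), we obtain:

\begin{corollary}\label{cor:consequences}
Assume Vojta's inequality, and let $n\geq 2$ and $\epsilon>0$.
\begin{enumerate}[$($a$)$]
\item\label{it:rad} The number of fields of degree $n$ unramified at all primes not dividing a positive integer $R$ is $O(R^\epsilon)$.
\item\label{it:tors} For each $\ell\geq1$, every field $K$ of degree $n$ has $\#\Cl(K)[\ell]\ll|\Disc K|^\epsilon$.
\item\label{it:Malle} Let $k$ be a number field and $G\subseteq S_n$ a transitive group. The number of degree $n$ extensions of $k$ with Galois group $G$ and relative discriminant of norm at most $X$ is $O(X^{1/a(G)+\epsilon})$.
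\end{enumerate}
\end{corollary}

Part \ref{it:tors} is the $\ell$-torsion conjecture, which goes back to Brumer--Silverman \cite{BS} and Duke \cite{Duke}. Part \ref{it:Malle} is the upper bound in Malle's weak conjecture \cite{Malle}.

The proof of Theorem \ref{thm:main} regards tuples of algebraic integers as integral points on a quotient of affine space, as in \cite{EV06}. That conjectures on rational points of such quotients should govern field counts was observed there and developed by Yasuda \cite{Yasuda}. We count the points by the method of Ben-Porath \cite{BP}, who introduced linear slices and auxiliary variables to count polynomials with Galois group smaller than $S_n$. We need a version for weighted boxes that is uniform under rescaling of the coordinates. The uniformity lets us treat the equation $\operatorname{disc}f=Dy^2$ with $D$ large.

The proof of Theorem \ref{thm:DMC} imitates the fact that a cover of a curve cannot be deformed while its branch points stay fixed. We show that many multiplication tables of one discriminant, all satisfying one linear congruence, force one of the tables to have a small first-order deformation preserving that congruence. A random congruence to a suitable modulus leaves most tables with no such deformation. Several ingredients have precedents. Short lattice vectors serve as substitutes for derivatives in Vojta \cite[Chapter 6]{Vojta} and Pasten \cite{Pasten}. High fibre powers are used to gain uniformity by Caporaso--Harris--Mazur \cite{CHM}. McKinnon \cite{McKinnon} deduces point counts from Vojta's inequality through repulsion. Ellenberg--Satriano--Zureick-Brown \cite{ESZB} relate the conjectures of Vojta and Malle through an expected deformation dimension.

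Section \ref{sec:bases} collects facts about integral bases. Section \ref{sec:quotients} proves the counting result for quotients, and Section \ref{sec:fields} deduces Theorem \ref{thm:main}. Section \ref{sec:Vojta} constructs the deformations, and Section \ref{sec:DMC} proves Theorem \ref{thm:DMC} and its corollary. The last two sections can be read directly after Section \ref{sec:bases}.

\section{Integral bases}\label{sec:bases}

Fix an embedding $\Qbar\subset\CC$. Let $K$ be a number field of degree $n$ and discriminant $D$, with embeddings $\sigma_1,\dots,\sigma_n$ into $\Qbar$. For $\alpha\in K$ put
\[
 \house{\alpha}=\max_i|\sigma_i(\alpha)|.
\]
We identify $\alpha$ with the point $(\sigma_1(\alpha),\dots,\sigma_n(\alpha))\in\Qbar^n$ when convenient.

\begin{lemma}\label{lem:reduced}
There are a $\ZZ$-basis $1=\omega_1,\dots,\omega_n$ of $\OO_K$ and powers of two $1=\lambda_1\leq\dots\leq\lambda_n$ such that
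\[
 \lambda_1\cdots\lambda_n\asymp|D|^{1/2}
 \quad\text{and}\quad
 \Bigl\lVert\sum_j a_j\omega_j\Bigr\rVert\asymp\max_j|a_j|\lambda_j\quad(a_j\in\QQ),
\]
with constants depending only on $n$.
\end{lemma}
\begin{proof}
The element $1$ is a shortest nonzero vector of $\OO_K$ for the form $\frac1n\sum_i|\sigma_i(\alpha)|^2$, by the inequality of arithmetic and geometric means. Extend it to a Minkowski-reduced basis and round the lengths down to powers of two. The two estimates are the usual near-orthogonality of a reduced basis.
\end{proof}

Fix such a basis for each $K$, and for $Y\geq|D|$ let
\[
 B_K(Y)=\Bigl\{\sum_j a_j\omega_j: a_j\in\ZZ,\ |a_j|\leq Y/\lambda_j\Bigr\}\subset\Qbar^n.
\]
Every $\alpha\in B_K(Y)$ has $\house{\alpha}\ll Y$.

\begin{lemma}\label{lem:box}
Let $\psi$ be a nonzero complex polynomial in $rn$ variables of degree at most $C$. If $Y\geq |D|$ and $Y$ is large in terms of $n,r,C$, then $\psi$ is nonzero at $\gg_{n,r} Y^{rn}|D|^{-r/2}$ points of $B_K(Y)^r$.
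\end{lemma}
\begin{proof}
After an invertible linear change of variables, $B_K(Y)^r$ is a product of intervals of integers. It has $\gg Y^{rn}|D|^{-r/2}$ points, and each side has length $\gg Y^{1/2}$. By the Schwartz--Zippel lemma, $\psi$ vanishes on a proportion $O(CY^{-1/2})$ of it.
\end{proof}

\begin{defn}
Let $1=\omega_1,\dots,\omega_n$ be any $\ZZ$-basis of $\OO_K$, not necessarily reduced. Its \emph{table} is the vector $c=(c_{ij}^k)\in\ZZ^{n^3}$ given by $\omega_i\omega_j=\sum_kc_{ij}^k\omega_k$. For a $\ZZ$-linear map $\xi\colon\OO_K\to\OO_K$, define $\partial_c\xi\in\ZZ^{n^3}$ by
\begin{equation}\label{eq:partial}
 \xi(\omega_i)\omega_j+\omega_i\xi(\omega_j)-\xi(\omega_i\omega_j)=\sum_k(\partial_c\xi)_{ij}^k\,\omega_k.
\end{equation}
We call $\xi$ \emph{$\rho$-small} for $c$ if $\house{\xi(\omega_j)}\leq\rho\house{\omega_j}$ for all $j$.
\end{defn}

Thus $\partial_c\xi$ is the first-order change in the table when the basis moves in the direction $\xi$. In this paper, a table always comes from the full ring of integers of a field. It determines the field and the basis up to isomorphism, so at most $n$ bases of $\OO_K$ share a table. The discriminant $D$ and the coefficients of the characteristic polynomial of each $\omega_j$ are universal integer polynomials in $c$.

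\begin{lemma}\label{lem:rigid}
Let $q\nmid D$ be a prime. If $\partial_c\xi\equiv0\pmod q$, then $\xi(\OO_K)\subseteq q\OO_K$.
\end{lemma}
\begin{proof}
The hypothesis says that $\xi$ induces an $\FF_q$-derivation of $\OO_K/q\OO_K$. This algebra is \'etale, so it has no nonzero derivations.
\end{proof}

\section{Integral points on finite quotients}\label{sec:quotients}

Let $\Gamma\subset\mathrm{SL}_d(\QQ)$ be a finite group, and let $\phi_1,\dots,\phi_s$ generate its ring of invariants in $\QQ[x]=\QQ[x_1,\dots,x_d]$. Let $w_1,\dots,w_s$ and $\kappa$ be positive rational numbers. We say that $\kappa$ is an \emph{admissible exponent} for the weights $w_i$ if the following holds. Whenever $\tau\geq0$ and $v$ is a real valuation of $\CC(x)$, trivial on $\CC$, with $v(\phi_i)\geq-w_i\tau$ for all $i$, there is a basis $f_1,\dots,f_d$ of the linear forms in $x$ with
\[
 v(f_1)+\dots+v(f_d)\geq-\kappa\tau.
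\]

\begin{theorem}\label{thm:quotient}
Let $\kappa$ be admissible, and let $\epsilon,C_0>0$. There is a constant $C$ with the following property. For every $Y\geq1$ and every $t\in(\Qbar^\times)^s$, some nonzero polynomial of degree at most $C$ vanishes at all but at most $CY^{\kappa+\epsilon}$ points of
\[
 \Omega(t,Y)=\bigl\{x\in\Qbar^d: t_i\phi_i(x)\in\ZZ\text{ and }|t_i\phi_i(x)|\leq C_0Y^{w_i}\text{ for all }i\bigr\}.
\]
\end{theorem}

\subsection{The uniform Bombieri--Lang theorem}
An irreducible variety of positive dimension is of \emph{general type} if a smooth projective model has big canonical class. We quote two results.

\begin{theorem}[Alp\"oge et al.\ \cite{Alpoge}; see \cite{BP}, Theorem 2.16]\label{thm:BL}
For each $\Delta\geq1$ there is a constant $C_\Delta$ with the following property. Let $N\leq\Delta$, and let $W\subseteq\Qbar^N$ be cut out by polynomials of degree at most $\Delta$. Then $W\cap\QQ^N$ is covered by at most $C_\Delta$ irreducible closed subsets of $W$. Each of them is cut out by polynomials of degree at most $C_\Delta$, and is either a point or a positive-dimensional variety not of general type.
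\end{theorem}

\begin{lemma}[Davidson--Wooley; see \cite{BP}, Lemma 2.18]\label{lem:DW}
For a complex projective variety $W$, let $E_b(W)$ be the union of its positive-dimensional irreducible subvarieties of degree at most $b$ that are not of general type.
\begin{enumerate}[$($a$)$]
\item If $W$ is irreducible and of general type, then $E_b(W)$ is not Zariski dense in $W$.
\item If $\mathcal W\subseteq\PP^N\times T$ is a projective family over a complex variety $T$, then $\bigcup_{y\in T(\CC)}E_b(\mathcal W_y)$ is constructible in $\mathcal W$.
\end{enumerate}
\end{lemma}

\subsection{Auxiliary variables}
We adjoin variables as in \cite{BP}. Choose an integer $M\geq\max(2,2/\epsilon)$ with $M\kappa\in\ZZ$, and a positive integer $e$ with $e/w_i\in\ZZ$ for all $i$. Choose an integer $k$ so large that
\begin{equation}\label{eq:h}
 h=eMk-M\kappa-2
\end{equation}
is at least $\max(eM,k)$. Let $u=(u_1,\dots,u_h)$ be new variables, and let $\pi\colon\Aff^{d+h}\to\Aff^N$ have the coordinates
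\[
 \phi_i(x),\quad \phi_i(x)^{e/w_i},\quad u_j,\quad u_j^{eM}.
\]
Its image $Z$ is closed and isomorphic to $(\Aff^d/\Gamma)\times\Aff^h$. Working over $\CC$, let $\widetilde Z$ be a resolution of the projective closure $\overline Z\subseteq\PP^N$. Let $L$ be the pullback to $\widetilde Z$ of the hyperplane at infinity.

\begin{lemma}\label{lem:big}
The divisor $K_{\widetilde Z}+kL$ is big.
\end{lemma}
\begin{proof}
The form $\varpi=dx_1\wedge\dots\wedge dx_d\wedge du_1\wedge\dots\wedge du_h$ is $\Gamma$-invariant, so it descends to $\widetilde Z$. Put
\[
 a=k-\frac1{eM}=\frac{\kappa}{e}+\frac{h+1}{eM}.
\]
Since $L$ is big, it suffices to prove that $\operatorname{div}\varpi+aL\geq0$.

Let $E$ be a prime divisor of $\widetilde Z$, and let $\mu\geq0$ be its multiplicity in $L$. Then $\mu$ is the largest order of pole along $E$ of a coordinate of $\pi$. Choose a prime divisor $E'$ above $E$ on the normalization of $\widetilde Z$ in $\CC(x,u)$. Let $r$ be its ramification index, and put $v=\ord_{E'}/r$. The Hurwitz formula gives
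\begin{equation}\label{eq:Hurwitz}
 1+\ord_E\varpi=\frac{1+\ord_{E'}\varpi}{r}.
\end{equation}

Suppose that $\mu=0$. The $x_i$ are integral over $\CC[\phi_1,\dots,\phi_s]$, so all the $x_i$ and $u_j$ are regular along $E'$. The right side of \eqref{eq:Hurwitz} is then positive, and the integer $\ord_E\varpi$ is nonnegative.

Suppose that $\mu\geq1$. We have $v(\phi_i)\geq-w_i\mu/e$ and $v(u_j)\geq-\mu/(eM)$. Take the linear forms $f_i$ given by admissibility with $\tau=\mu/e$. Up to a constant, $\varpi/(\prod f_i\prod u_j)$ is a wedge product of logarithmic differentials, so it has at most a simple pole along $E'$. By \eqref{eq:Hurwitz},
\[
 \ord_E\varpi\geq-1-\frac{\kappa\mu}{e}+\sum_jv(u_j).
\]
There are two possibilities:
\begin{itemize}
\item If every $v(u_j)\geq0$, then $\ord_E\varpi\geq-(1+\kappa/e)\mu\geq-a\mu$, because $h\geq eM$.
\item If some $v(u_j)<0$, then $\mu\geq eM$, because $v(u_j)=\ord_Eu_j$ is an integer. Hence
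\[
 \ord_E\varpi\geq-\frac{\mu}{eM}-\frac{\kappa\mu}{e}-\frac{h\mu}{eM}=-a\mu.\qedhere
\]
\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{thm:quotient}}
\begin{proof}
Let $T$ be the diagonal matrix that multiplies the four kinds of coordinates of $\pi$ by $t_i$, $t_i^{e/w_i}$, $1$, $1$ respectively. All affine-linear sections of all the varieties $TZ$ are cut out by polynomials of degree bounded independently of $t$. Let $b$ bound the degrees of the subvarieties that Theorem \ref{thm:BL} produces in these sections.

Since $k<\dim Z$, the intersection in $\widetilde Z$ of the pullbacks of $k$ general hyperplanes is smooth, irreducible, and of positive dimension. By adjunction, its canonical class is the restriction of $K_{\widetilde Z}+kL$. By Lemma \ref{lem:big}, this divisor is $\QQ$-linearly equivalent to the sum of an ample and an effective $\QQ$-divisor. A general intersection does not lie in the support of the latter. So the section of $\overline Z$ by $k$ general hyperplanes is irreducible and of general type.

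Let $\mathcal W$ be the family of all sections of $\overline Z$ by $k$ linear forms. It is a vector bundle over $\overline Z$, hence irreducible. By Lemma \ref{lem:DW}, the union of the sets $E_b$ of its fibres is constructible and is not dense in a general fibre. It is therefore not dense in $\mathcal W$. The part of $\mathcal W$ above $Z$ is $Z\times\Mat_{k\times N}$, where $(z,A)$ stands for the point $z$ on the section $\{z':Az'=Az\}$. Thus there is a nonzero polynomial $\Psi(x,u,A)$, independent of $t$ and $Y$, that vanishes whenever $\pi(x,u)$ lies in $E_b$ of its section.

Given $t$, choose an integer matrix $A_0$ with entries in $[0,\deg\Psi]$ such that $\Psi_t(x,u)=\Psi(x,u,A_0T)$ is not identically zero. Let $\psi(x)$ be a nonzero coefficient of $\Psi_t$ as a polynomial in $u$. Put $U=\lceil2(1+\deg\Psi)Y^{1/M}\rceil$, and consider
\[
 \Sigma=\bigl\{(x,u): x\in\Omega(t,Y),\ u\in\{1,\dots,U\}^h,\ \Psi_t(x,u)\neq0\bigr\}.
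\]
By the Schwartz--Zippel lemma, each $x\in\Omega(t,Y)$ with $\psi(x)\neq0$ has at least $U^h/2$ lifts to $\Sigma$.

For $(x,u)\in\Sigma$, the point $T\pi(x,u)$ has integer coordinates of size $O(Y^e)$. So $A_0T\pi(x,u)$ takes $O(Y^{ek})$ values. Each value determines a section of $TZ$, to which we apply Theorem \ref{thm:BL}. By the choice of $\Psi$, no point of $T\pi(\Sigma)$ lies on one of the resulting positive-dimensional subvarieties. So each section contains $O(1)$ such points. The fibres of $\pi$ have at most $\#\Gamma$ elements, and hence $\#\Sigma\ll Y^{ek}$. By \eqref{eq:h},
\[
 \#\{x\in\Omega(t,Y):\psi(x)\neq0\}\ll Y^{ek-h/M}=Y^{\kappa+2/M}\leq Y^{\kappa+\epsilon}.\qedhere
\]
\end{proof}

\section{Counting fields through their integers}\label{sec:fields}

We now prove Theorem \ref{thm:main}. We may assume that $X$ and $|D|$ are large. Write
\[
 p_j=\sum_{i=1}^nx_i^j,\qquad \delta=\prod_{i<j}(x_i-x_j).
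\]
Two observations will be used in all three cases.

First, if $v(p_j)\geq-j\tau$ for $1\leq j\leq n$, then
\begin{equation}\label{eq:roots}
 v(x_i)\geq-\tau\quad\text{for all }i.
\end{equation}
Indeed, Newton's identities give the same bounds for the elementary symmetric functions as for the $p_j$, and the Newton polygon of $\prod_i(z-x_i)$ gives \eqref{eq:roots}.

Second, a point $x\in B_K(Y)$ with $\delta(x)\neq0$ determines $K$, since $K\cong\QQ(x_1)$. Suppose then that $d=rn$, and that $\mathcal F$ is a set of nonisomorphic fields with $|\Disc K|\leq Y$ and $B_K(Y)^r\subseteq\Omega(t,Y)$. Let $\psi$ be the polynomial of Theorem \ref{thm:quotient}. Applying Lemma \ref{lem:box} to $\delta\psi$, where $\delta$ is taken in the first $n$ variables, we obtain
\begin{equation}\label{eq:sum}
 \sum_{K\in\mathcal F}|\Disc K|^{-r/2}\ll Y^{\kappa-rn+\epsilon}.
\end{equation}

\subsection{A given discriminant}
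Take $r=1$ and $\Gamma=A_n$. The invariants are generated by $p_1,\dots,p_n,\delta$. Give $p_j$ the weight $j$, and give $\delta$ the weight $\binom n2-\frac12$.

\begin{lemma}
For these weights, $\kappa=n-1/n$ is admissible.
\end{lemma}
\begin{proof}
The average over $i$ of $\sum_{j\neq i}v(x_j-x_i)$ is $\frac2nv(\delta)$. So for some $i$,
\[
 \sum_{j\neq i}v(x_j-x_i)\geq-\frac2n\Bigl(\binom n2-\frac12\Bigr)\tau=-\Bigl(n-1-\frac1n\Bigr)\tau.
\]
Take the basis formed by $x_i$ and the $x_j-x_i$ with $j\neq i$, and apply \eqref{eq:roots} to $x_i$.
\end{proof}

Let $Y=|D|$. Take the scaling factor $t_i$ to be $1$ for each $p_j$ and $1/\sqrt D$ for $\delta$. Suppose that $\Disc K=D$ and $\alpha\in B_K(Y)$. Then $p_j(\alpha)=\Tr\alpha^j$ is an integer of size $O(Y^j)$. Also $\delta(\alpha)/\sqrt D$ is either $0$ or $\pm[\OO_K:\ZZ[\alpha]]$, so it is an integer of size $O(Y^{\binom n2-\frac12})$. Thus $B_K(Y)\subseteq\Omega(t,Y)$ for a constant $C_0$ depending only on $n$. Now \eqref{eq:sum} reads
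\[
 M_n(D)\,|D|^{-1/2}\ll|D|^{-1/n+\epsilon},
\]
which is \eqref{eq:given}.

\subsection{All discriminants}
Take $r=2$, and let $\Gamma=S_n$ permute $x_1,\dots,x_n$ and $y_1,\dots,y_n$ simultaneously. This action has determinant one. By Weyl's theorem, its invariants are generated by the sums $\sum_ix_i^ay_i^b$ with $1\leq a+b\leq n$, to which we give the weights $a+b$. Applying \eqref{eq:roots} to $x$ and to $y$ shows that $\kappa=2n$ is admissible.

Let $Y=X$ and all $t_i=1$. At $(\alpha,\beta)\in B_K(Y)^2$, the invariants take the integer values $\Tr(\alpha^a\beta^b)=O(Y^{a+b})$. So \eqref{eq:sum} gives
\[
 \sum_{|\Disc K|\leq X}\frac1{|\Disc K|}\ll X^\epsilon,
\]
and \eqref{eq:all} follows.

\subsection{Square discriminants}
Take $r=1$ and $\Gamma=A_n$ again, but give $\delta$ its natural weight $\binom n2$. Then $\kappa=n$ is admissible by \eqref{eq:roots}. If $\Disc K$ is a square, then $\delta(\alpha)\in\ZZ$ for all $\alpha\in\OO_K$. With $Y=X$ and all $t_i=1$, inequality \eqref{eq:sum} gives $N_n^\square(X)X^{-1/2}\ll X^\epsilon$. This is \eqref{eq:square}, and the proof of Theorem \ref{thm:main} is complete. \qed

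\section{Deformations of multiplication tables}\label{sec:Vojta}

The hypothesis of Theorem \ref{thm:DMC} is the case over $\QQ$ of Vojta's Main Conjecture \cite[Conjecture 3.4.3]{Vojta}. For a divisor $B$ and a finite set $S$ of places, $m_S(B,P)$ denotes the sum over $v\in S$ of the local Weil functions of $B$ at $P$. Heights are logarithmic.

\begin{vojta}
Let $W$ be a smooth projective geometrically irreducible variety over $\QQ$. Let $B$ be a reduced divisor with simple normal crossings, $A$ an ample divisor, $S\ni\infty$ a finite set of places, and $\epsilon>0$. Then
\[
 m_S(B,P)+h_{K_W}(P)\leq\epsilon h_A(P)+O(1)
\]
for all $P\in W(\QQ)$ outside a proper closed subset. The subset and the constant may depend on all the data.
\end{vojta}

We use neither points of higher degree nor any uniformity in $W$. The goal of this section is the following.

\begin{theorem}\label{thm:deform}
Assume Vojta's inequality. For each $n\geq2$ and $\eta>0$ there is an integer $M_0$ with the following property. Let $H\geq2$, let $D,q,a$ be integers with $q\geq1$, and let $\Lambda$ be an integer linear form on $\ZZ^{n^3}$. Let $\mathcal C$ be a set of at least $M_0$ tables of discriminant $D$, all satisfying
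\[
 \Lambda(c)\equiv a\pmod q.
\]
Suppose that $D$, $q$, $a$, the coefficients of $\Lambda$, and the entries of the tables have absolute value at most $H$. Then for some $c\in\mathcal C$ there is a nonzero $H^\eta$-small map $\xi$ with
\[
 \Lambda(\partial_c\xi)\equiv0\pmod q.
\]
\end{theorem}

\subsection{Logarithmic differentials}

\begin{lemma}\label{lem:log}
Let $U$ be a smooth irreducible variety over $\QQ$ with function field $F$, and let $B$ be a simple normal crossings divisor on $U$. Let $g_1,\dots,g_n$ be the roots, with multiplicity, of a monic polynomial over $F$. Suppose that its splitting field is unramified at every prime divisor of $U$ outside $B$. Write $e_k$ for the $k$th elementary symmetric polynomial.
\begin{enumerate}[$($a$)$]
\item\label{it:dg} If the polynomial has coefficients regular on $U$, then $e_k(dg_1,\dots,dg_n)$ is a regular section of $\Sym^k\Omega^1_U(\log B)$.
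\item\label{it:dlog} If its coefficients are regular on $U\setminus B$ and its constant term is a unit there, then $e_k(dg_1/g_1,\dots,dg_n/g_n)$ is a regular section of $\Sym^k\Omega_U^1(\log B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both expressions are Galois invariant, so they are rational sections of a vector bundle on $U$. It suffices to check regularity at each prime divisor $E$. Let $R$ be a valuation ring of the splitting field above $E$.

If $E\not\subseteq B$, then $R$ is unramified, and $\Omega_U^1\otimes R=\Omega^1_R$. This module contains $dg_i$ in case \ref{it:dg}. It contains $dg_i/g_i$ in case \ref{it:dlog}, since the $g_i$ are then units of $R$.

If $E\subseteq B$, then $\Omega^1_U(\log B)\otimes R$ is the module of logarithmic differentials of $R$, because ramification in characteristic zero is tame. It contains $dg$ for every $g\in R$, and $dg/g$ for every nonzero $g$ in the fraction field.
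\end{proof}

\subsection{A variety attached to a sequence of counterexamples}
Suppose that Theorem \ref{thm:deform} fails for some $n$ and $\eta$. Then for each $\nu\geq1$ there is a counterexample $(H_\nu,D_\nu,q_\nu,a_\nu,\Lambda_\nu,\mathcal C_\nu)$ with $\#\mathcal C_\nu\geq\nu$. In particular $H_\nu\to\infty$. We refer to $q$, $a$, and the coefficients of $\Lambda$ as the \emph{parameters}. There are $t=n^3+2$ of them. Fix an integer $m>t$ with
\begin{equation}\label{eq:m}
 \frac{t+2}{m-t}<\eta.
\end{equation}

Fix a nonprincipal ultrafilter on the indices $\nu$. The words ``almost all $\nu$'' will refer to it. Let ${}^*\QQ$ be the resulting ultrapower of $\QQ$. The parameters and $D$ define elements of ${}^*\QQ$.

The ultraproduct of the $\mathcal C_\nu$ is uncountable, since $\#\mathcal C_\nu\to\infty$. On the other hand, only countably many vectors are algebraic over a given finitely generated field. We can therefore choose elements $c^{(1)},\dots,c^{(m)}$ of this ultraproduct, each having a coordinate transcendental over the field generated by the earlier ones. Let $F\subset{}^*\QQ$ be generated by their coordinates and the parameters. Its transcendence degree is at least $m$. Moreover $\QQ$ is algebraically closed in $F$, since it is algebraically closed in ${}^*\QQ$.

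Each $c^{(i)}$ defines an \'etale $F$-algebra with a basis $1=\omega^{(i)}_1,\dots,\omega^{(i)}_n$ of discriminant $D$. Let $\Phi\subset F$ be the finite set consisting of the parameters, the entries of the $c^{(i)}$, and the elements
\[
 D,\qquad \Nm\omega_j^{(i)},\qquad z^{(i)}=\frac{\Lambda(c^{(i)})-a}{q}.
\]
Each $f\in\Phi$ is represented by a sequence of integers $f_\nu$ of size $H_\nu^{O(1)}$. The elements $q$, $D$, and $\Nm\omega_j^{(i)}$ are nonzero.

By resolution of singularities, there are a smooth projective geometrically irreducible variety $W$ over $\QQ$ with function field $F$, and a simple normal crossings divisor $B$, such that:
\begin{itemize}
\item every $f\in\Phi$ is a morphism $W\to\PP^1$, and the zeros and poles of each nonzero $f\in\Phi$ lie in $B$;
\item the parameters and the entries of the $c^{(i)}$ give an immersion of $W\setminus B$ into affine space.
\end{itemize}
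We have $\dim W\geq m$. The inclusion $F\subset{}^*\QQ$ is a ${}^*\QQ$-point of $W$ lying over the generic point. Represent it by a sequence $P_\nu\in W(\QQ)$. For almost all $\nu$, we have $f(P_\nu)=f_\nu$ for all $f\in\Phi$. Any given proper closed subset of $W$ is avoided by $P_\nu$ for almost all $\nu$.

From now on we drop the index $\nu$. Assertions about $P$ hold for almost all $\nu$. Implied constants may depend on $W$ and on the other fixed choices, but not on $\nu$.

Let $U\subseteq W$ be the open set where all $f\in\Phi$ are finite, and let $B_0\subseteq B$ be the reduced divisor of zeros of $D$. Each $c^{(i)}$ defines a finite free $\OO_U$-algebra, which is \'etale away from $B_0$. So Lemma \ref{lem:log} applies to the characteristic polynomial of each $\omega_j^{(i)}$ in two ways. Part \ref{it:dg} applies on $(U,B_0\cap U)$, and part \ref{it:dlog} applies on $(W,B)$.

\subsection{A lattice of tangent vectors}
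Choose a finite set $S\ni\infty$ of places so large that these objects spread out over the ring of $S$-integers. Specifically, we require:
\begin{itemize}
\item $W$ has a smooth projective model $\mathcal W$, on which $B$ and $B_0$ extend to relative normal crossings divisors $\mathcal B$ and $\mathcal B_0$;
\item each $f\in\Phi$ extends to a morphism $\mathcal W\to\PP^1$, and $\mathcal B_0$ is at most the divisor of zeros of $D$;
\item the sections from Lemma \ref{lem:log}\ref{it:dg} extend to sections of $\Sym^k\Omega^1_{\mathcal W}(\log\mathcal B_0)$ on the open set $\mathcal U$ where all $f\in\Phi$ are finite.
\end{itemize}
Since every $f(P)$ is an integer, $P\in\mathcal U(\ZZ_p)$ for each $p\notin S$.

As $P\notin B$, the tangent space $T_PW$ is also the fibre at $P$ of $T_W(-\log B)$ and of $T_W(-\log B_0)$. We put a norm $|\cdot|_v$ on it at every place $v$:
\begin{itemize}
\item For $v\in S$, use a fixed continuous norm on $T_W(-\log B)$ over the compact space $W(\QQ_v)$. We take it Euclidean for $v=\infty$ and ultrametric otherwise.
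\item For $p\notin S$, let the unit ball be the fibre of $T_{\mathcal W}(-\log\mathcal B_0)$ along the $\ZZ_p$-point $P$.
\end{itemize}
Let $T$ be the lattice of $\theta\in T_PW$ with $|\theta|_p\leq1$ for all primes $p$. Its covolume is measured with $|\cdot|_\infty$.

\begin{lemma}\label{lem:covol}
We have $\covol T\ll H^2$.
\end{lemma}
\begin{proof}
Let $\varpi$ be a nonzero element of the fibre of $K_W$ at $P$, and give that fibre the dual determinant norms. By the product formula,
\[
 \log\covol T=-\sum_v\log|\varpi|_v+O(1).
\]
The norm at $v$ comes from a fixed metric on $K_W+B$ if $v\in S$, and from the model of $K_W+B_0$ otherwise. Hence
\[
 \log\covol T=h_{K_W}(P)+m_S(B,P)+\sum_{p\notin S}(P\cdot\mathcal B_0)_p\log p+O(1).
\]
Each intersection multiplicity $(P\cdot\mathcal B_0)_p$ is at most $v_p(D)$. So the last sum is at most $\log|D|\leq\log H$.

Let $A$ be very ample. The affine coordinates of the corresponding embedding are fixed rational functions of the elements of $\Phi$. So $h_A(P)\leq C_1\log H$ for some constant $C_1>0$. Vojta's inequality with $\epsilon=1/C_1$ now gives
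\[
 h_{K_W}(P)+m_S(B,P)\leq\log H+O(1),
\]
since $P$ avoids the exceptional subset. Adding the two bounds proves the lemma.
\end{proof}

Note that the exponent $2$ does not depend on $m$.

Next we interpret tangent vectors as deformations. Fix $i$, and let $K$, $\omega_j$, $c$ be the field, basis, and table obtained from $c^{(i)}$ at $P$. A vector $\theta\in T_PW$ is a point of $W\setminus B$ with values in the dual numbers $\QQ[\iota]$, where $\iota^2=0$. The algebra at this point is \'etale over $\QQ[\iota]$. So it has a unique isomorphism with $K[\iota]$ that is the identity modulo $\iota$. Under this isomorphism its basis becomes $\omega_j+\iota\xi_\theta(\omega_j)$, for a $\QQ$-linear map $\xi_\theta\colon K\to K$ that depends linearly on $\theta$. Its table is $c+\iota\,\theta(c^{(i)})$. Comparing coefficients of $\iota$ in the products of basis elements, and using \eqref{eq:partial} for $\QQ$-linear maps, we get
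\begin{equation}\label{eq:thetac}
 \partial_c\xi_\theta=\theta(c^{(i)}).
\end{equation}

\begin{lemma}\label{lem:integral}
There is a positive integer $N_0$, independent of $\nu$, such that for all $\theta\in N_0T$:
\begin{enumerate}[$($a$)$]
\item\label{it:f} $\theta(f)\in\ZZ$ and $|\theta(f)|\ll|f(P)|\,|\theta|_\infty$ for every $f\in\Phi$;
\item\label{it:xi} $\xi_\theta(\omega_j)\in\OO_K$ and $\house{\xi_\theta(\omega_j)}\ll\house{\omega_j}\,|\theta|_\infty$ for all $i$ and $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta\in T$. For \ref{it:f}, we may assume that $f\neq0$. The form $df/f$ is a global section of $\Omega_W^1(\log B)$. By compactness, $|\theta(f)|_v\ll|f(P)|_v|\theta|_v$ for $v\in S$. For $p\notin S$, the form $df$ is regular on $\mathcal U$, so $\theta(f)\in\ZZ_p$. This proves the estimate. As $f(P)\in\ZZ$, it also bounds the denominator of $\theta(f)$ independently of $\nu$.

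For \ref{it:xi}, let $g_1,\dots,g_n$ be the roots of the characteristic polynomial of $\omega_j^{(i)}$. Pass to an \'etale cover of $W\setminus B$ that splits the algebra, and lift $P$ and $\theta$ to it over $\Qbar$. With a suitable ordering of the embeddings of $K$,
\[
 g_r(P)=\sigma_r(\omega_j),\qquad dg_r(\theta)=\sigma_r(\xi_\theta(\omega_j)).
\]
So the sections in parts \ref{it:dg} and \ref{it:dlog} of Lemma \ref{lem:log}, evaluated at $\theta$, are up to sign the coefficients of the characteristic polynomials of $\xi_\theta(\omega_j)$ and of $\xi_\theta(\omega_j)/\omega_j$, respectively.

For $p\notin S$, the coefficients of the first polynomial lie in $\ZZ_p$. Hence $\xi_\theta(\omega_j)$ is integral at $p$. For $v\in S$, the $k$th coefficient of the second polynomial has $v$-adic size $O(|\theta|_v^k)$, by compactness. So every root of that polynomial has $v$-adic size $O(|\theta|_v)$. At $v=\infty$ this is the claimed estimate. At the finite places of $S$ it bounds the denominator of $\xi_\theta(\omega_j)$, since $\omega_j$ is integral.

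Choose $N_0$ to clear all these denominators.
\end{proof}

\subsection{Proof of Theorem \ref{thm:deform}}
\begin{proof}
Let
\[
 T_0=\{\theta\in N_0T:\theta(f)=0\text{ for each of the $t$ parameters }f\}.
\]
This lattice has rank at least $m-t$. By Lemma \ref{lem:integral}\ref{it:f}, each map $\theta\mapsto\theta(f)$ occurring here is an integer-valued linear functional of norm $O(H)$.

The kernel of a primitive integer functional on a Euclidean lattice has covolume equal to the norm of the functional times the covolume of the lattice. We apply this $t$ times. At each step we divide the functional by its content, or skip it if it has become zero. With Lemma \ref{lem:covol}, we obtain
\[
 \covol T_0\ll H^{t+2}.
\]
By Minkowski's theorem, there is a nonzero $\theta\in T_0$ with $|\theta|_\infty\ll H^{(t+2)/(m-t)}$.

The parameters and the tables give an immersion of $W\setminus B$, and $\theta$ kills the parameters. So $\theta(c^{(i)})\neq0$ for some $i$. Let $c\in\mathcal C$ be the corresponding table, and put $\xi=\xi_\theta$. Then $\xi\neq0$ by \eqref{eq:thetac}. By Lemma \ref{lem:integral}\ref{it:xi}, it maps $\OO_K$ into $\OO_K$. By the same lemma and \eqref{eq:m}, it is $H^\eta$-small once $H$ is large.

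Finally, apply $\theta$ to the identity $\Lambda(c^{(i)})=a+qz^{(i)}$. Since $\theta$ kills the parameters, \eqref{eq:thetac} and Lemma \ref{lem:integral}\ref{it:f} give
\[
 \Lambda(\partial_c\xi)=q\,\theta(z^{(i)})\equiv0\pmod q.
\]
So the conclusion of the theorem holds for almost all $\nu$. This contradicts the choice of the sequence.
\end{proof}

\section{Counting fields through their tables}\label{sec:DMC}

It remains to compare the number of nearly reduced bases of $\OO_K$ with the number of their small deformations. Both depend on the shape of the lattice $\OO_K$, but they depend on it in the same way.

\subsection{Proof of Theorem \ref{thm:DMC}}
\begin{proof}
Fix $0<\eta\leq1/(4n^2)$, and assume that $|D|$ is large in terms of $n$ and $\eta$. Put $H=|D|^n$. There are $O(\log^n|D|)$ possibilities for the tuple $(\lambda_1,\dots,\lambda_n)$ of Lemma \ref{lem:reduced}. Fix one, and let $M$ be the number of fields of discriminant $D$ that have it. Put
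\[
 J=\prod_{k<j}\frac{\lambda_j}{\lambda_k}\ll|D|^{n/2}.
\]

For each of these fields, consider the $J$ bases
\[
 \omega'_j=\omega_j+\sum_{k<j}a_{jk}\omega_k,\qquad a_{jk}\in\ZZ,\quad 0\leq a_{jk}<\lambda_j/\lambda_k.
\]
They satisfy $\omega_1'=1$ and $\house{\omega_j'}\ll\lambda_j$. Let $\mathcal T$ be the set of all their tables, so that
\begin{equation}\label{eq:tables}
 \#\mathcal T\geq MJ/n.
\end{equation}
We have $\house{\omega'_i\omega'_j}\ll|D|$ and $\prod_j\house{\omega'_j}\ll|D|^{1/2}$. By Cramer's rule, the entries of the tables are $O(|D|)$, hence at most $H$ in absolute value.

For $c\in\mathcal T$, let $\Xi_c$ be the set of $H^\eta$-small maps for $c$. By Lemma \ref{lem:reduced}, the number of possibilities for $\xi(\omega'_j)$ is
\[
 \ll\prod_{k=1}^n\Bigl(1+H^\eta\frac{\lambda_j}{\lambda_k}\Bigr)\ll H^{n\eta}\prod_{k<j}\frac{\lambda_j}{\lambda_k}.
\]
Multiplying over $j$, we get $\#\Xi_c\leq Q$, where $Q=C_2H^{n^2\eta}J$ and $C_2\geq1$ depends only on $n$.

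Since $Q$ exceeds a fixed positive power of $|D|$, the interval $(2Q,4Q)$ contains more primes than $D$ has prime factors. Choose a prime $q\nmid D$ in it. Then $q\ll|D|^{3n/4}$, so $q\leq H$.

No nonzero $\xi\in\Xi_c$ is divisible by $q$. Otherwise the $q$ distinct maps $r\xi/q$ with $1\leq r\leq q$ would lie in $\Xi_c$, although $q>\#\Xi_c$. By Lemma \ref{lem:rigid}, therefore,
\[
 \partial_c\xi\not\equiv0\pmod q\quad\text{for all nonzero }\xi\in\Xi_c.
\]

Choose the coefficients of a linear form $\Lambda$ independently and uniformly from $\{0,\dots,q-1\}$. Call $c\in\mathcal T$ \emph{rigid} if $\Lambda(\partial_c\xi)\not\equiv0\pmod q$ for all nonzero $\xi\in\Xi_c$. A given table fails to be rigid with probability at most $Q/q<1/2$. So we can fix $\Lambda$ such that at least half of $\mathcal T$ is rigid.

By Theorem \ref{thm:deform}, for each $a\in\{0,\dots,q-1\}$ there are fewer than $M_0$ rigid tables with $\Lambda(c)\equiv a\pmod q$. Together with \eqref{eq:tables}, this gives
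\[
 \frac{MJ}{2n}\leq qM_0\ll H^{n^2\eta}J.
\]
Thus $M\ll|D|^{n^3\eta}$, and $M_n(D)\ll|D|^{n^3\eta}\log^n|D|$. As $\eta$ is arbitrarily small, the theorem follows.
\end{proof}

\begin{rem}
Maximality of the order is used in Lemma \ref{lem:integral}\ref{it:xi}. The argument there shows only that $\xi_\theta(\omega_j)$ is an algebraic integer. For a nonmaximal order, the maps $\xi$ to be counted would far outnumber the bases.
\end{rem}

\subsection{Proof of Corollary \ref{cor:consequences}}
\begin{proof}
The exponent of a prime in the discriminant of a number field is bounded in terms of the degree. So the discriminants in \ref{it:rad} divide $R^{O(1)}$, and there are $O(R^\epsilon)$ of them. Apply Theorem \ref{thm:DMC} to each, with a smaller $\epsilon$.

For \ref{it:tors}, we may assume that $\ell$ is prime, since $\#\Cl(K)[ab]\leq\#\Cl(K)[a]\cdot\#\Cl(K)[b]$. By class field theory, $K$ has $(\#\Cl(K)[\ell]-1)/(\ell-1)$ everywhere unramified cyclic extensions of degree $\ell$ in $\Qbar$. These have degree $n\ell$ over $\QQ$ and absolute discriminant $|\Disc K|^\ell$. At most $n\ell$ of them are isomorphic to a given field. Now apply Theorem \ref{thm:DMC} in degree $n\ell$.

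For \ref{it:Malle}, let $d$ be the norm of the relative discriminant of $K/k$. A ramified prime of $k$ above a rational prime $p>n$ is tame. Its exponent in the relative discriminant is the index of a generator of inertia, so it is at least $a(G)$. Hence $d$ is a bounded factor times an integer in which every prime occurs to exponent at least $a(G)$. There are $O(X^{1/a(G)})$ such $d\leq X$. For each of them, $|\Disc K|=|\Disc k|^nd$ is determined. So Theorem \ref{thm:DMC} in degree $n[k:\QQ]$ leaves $O(X^\epsilon)$ fields $K$, each admitting $O(1)$ embeddings of $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alpoge} L. Alp\"oge et al., \emph{Uniform Bombieri--Lang}, Lean formalization, 2026.

\bibitem{BP} O. Ben-Porath, \emph{Enumerative Galois theory via uniform Bombieri--Lang}, arXiv:2612.46628.

\bibitem{B4} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. (2) \textbf{162} (2005).

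\bibitem{B5} M. Bhargava, \emph{The density of discriminants of quintic rings and fields}, Ann. of Math. (2) \textbf{172} (2010).

\bibitem{BS} A. Brumer and J. H. Silverman, \emph{The number of elliptic curves over $\QQ$ with conductor $N$}, Manuscripta Math. \textbf{91} (1996).

\bibitem{CHM} L. Caporaso, J. Harris, and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem{CK} S. Chan and P. Koymans, \emph{A new pointwise bound for $3$-torsion of class groups}, preprint, 2025.

\bibitem{Couveignes} J.-M. Couveignes, \emph{Enumerating number fields}, Ann. of Math. (2) \textbf{192} (2020).

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A \textbf{322} (1971).

\bibitem{Duke} W. Duke, \emph{Bounds for arithmetic multiplicities}, Proceedings of the International Congress of Mathematicians (Berlin, 1998), Vol. II.

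\bibitem{ESZB} J. S. Ellenberg, M. Satriano, and D. Zureick-Brown, \emph{Heights on stacks and a generalized Batyrev--Manin--Malle conjecture}, Forum Math. Sigma \textbf{11} (2023).

\bibitem{EV05} J. S. Ellenberg and A. Venkatesh, \emph{Counting extensions of function fields with bounded discriminant and specified Galois group}, in Geometric Methods in Algebra and Number Theory, Progr. Math. 235, Birkh\"auser, 2005.

\bibitem{EV06} J. S. Ellenberg and A. Venkatesh, \emph{The number of extensions of a number field with fixed degree and bounded discriminant}, Ann. of Math. (2) \textbf{163} (2006).

\bibitem{EV07} J. S. Ellenberg and A. Venkatesh, \emph{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. IMRN (2007).

\bibitem{Kluners} J. Kl\"uners, \emph{The number of $S_4$-fields with given discriminant}, Acta Arith. \textbf{122} (2006).

\bibitem{LOT} R. J. Lemke Oliver and F. Thorne, \emph{Upper bounds on number fields of given degree and bounded discriminant}, Duke Math. J. \textbf{171} (2022).

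\bibitem{Malle} G. Malle, \emph{On the distribution of Galois groups}, J. Number Theory \textbf{92} (2002).

\bibitem{McKinnon} D. McKinnon, \emph{Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces}, Bull. Lond. Math. Soc. \textbf{43} (2011).

\bibitem{Announcement} \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

\bibitem{Pasten} H. Pasten, \emph{Arithmetic derivatives through geometry of numbers}, Canad. Math. Bull. \textbf{65} (2022).

\bibitem{PTW} L. B. Pierce, C. L. Turnage-Butterbaugh, and M. M. Wood, \emph{On a conjecture for $\ell$-torsion in class groups of number fields: from the perspective of moments}, Math. Res. Lett. \textbf{28} (2021).

\bibitem{Schmidt} W. M. Schmidt, \emph{Number fields of given degree and bounded discriminant}, Ast\'erisque \textbf{228} (1995).

\bibitem{Vojta} P. Vojta, \emph{Diophantine Approximations and Value Distribution Theory}, Lecture Notes in Math. 1239, Springer, 1987.

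\bibitem{Yasuda} T. Yasuda, \emph{Manin's conjecture vs.\ Malle's conjecture}, preprint, 2015.

\end{thebibliography}

\end{document}
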